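\documentclass{amsart}

\usepackage{hyperref}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage{enumitem}

\title[Harish-Chandra modules for $q$-deformed real groups]{The subrepresentation theorem and the Langlands classification for $q$-deformed real semisimple groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cV}{\mathcal{V}}
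\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fm}{\mathfrak{m}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ev}{ev}

\begin{document}

\begin{abstract}
We consider De Commer's $q$-deformation of a real semisimple group of arbitrary rank. We prove that its simple Harish-Chandra modules are admissible and embed into principal series modules, and that its group C*-algebra is liminal. We then establish a Langlands classification of the simple modules in terms of tempered modules over Levi subgroups.
\end{abstract}

\maketitle

\section*{Introduction}

Let $G$ be the group of real points of a simply connected semisimple group defined over $\R$, let $K$ be a maximal compact subgroup and let $q\in(0,1)$. Starting from Letzter's coideal $U_q(\fk)$, De Commer \cite{DC} has built a Hecke algebra $R_q(\fg,K)$ and a C*-algebra $C^*_q(G)$. We refer to the non-degenerate $R_q(\fg,K)$-modules as $(\fg,K)_q$-modules.

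For $G=\mathrm{SL}(2,\R)$, the simple ones were determined by Gaudillot-Estrada \cite[Theorem A]{GE1}. Each of them is a submodule of a principal series module, and the principal series is generically simple. The proof uses explicit operators between one-dimensional isotypical components, which are not available in general. In this paper we treat every $G$ by a different method.

Let $D$ index the simple restricted roots. Each subset $L\subset D$ gives a quantized Levi subgroup, whose Harish-Chandra modules we call \emph{$L$-modules}, and an induction functor $\Ind_L$ from $L$-modules to $(\fg,K)_q$-modules. For $L=\emptyset$, the simple $L$-modules are indexed by pairs $(\delta,\lambda)$. Here $\delta$ is an irreducible representation of the quantized $M$-part of a minimal parabolic subgroup, and $\lambda$ lies in a complex torus $\T$ whose dimension is the real rank of $G$. Inducing them gives the principal series $\Ind_q(\delta,\lambda)$.

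\begin{theoremA} $\quad$
\begin{enumerate}[label=(\roman*)]
\item If $\lambda$ lies outside a certain countable union of proper subvarieties of $\T$, then $\Ind_q(\delta,\lambda)$ is simple for every $\delta$.
\item A $K_q$-type $\sigma$ has multiplicity at most $\dim\sigma$ in any simple $(\fg,K)_q$-module and in any irreducible representation of $C_q^*(G)$. The C*-algebra $C_q^*(G)$ is liminal, hence of type I.
\item Every simple $(\fg,K)_q$-module is isomorphic to a submodule of $\Ind_q(\delta,\lambda)$ for some $(\delta,\lambda)$.
\end{enumerate}
\end{theoremA}

Our second result attaches a unique parameter to each simple module. A \emph{Langlands datum} is a pair $(L,\cY)$, where $\cY$ is a simple $L$-module which is tempered modulo the center and whose central parameter is strictly dominant (Definition \ref{datum}).

\begin{theoremB} $\quad$
\begin{enumerate}[label=(\arabic*)]
\item For every Langlands datum $(L,\cY)$, the module $\Ind_L\cY$ has a simple submodule $\mathrm{S}(L,\cY)$ which is contained in all its non-zero submodules.
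\item The map $(L,\cY)\mapsto \mathrm{S}(L,\cY)$ is a bijection from isomorphism classes of Langlands data onto isomorphism classes of simple $(\fg,K)_q$-modules.
\end{enumerate}
\end{theoremB}

Like its classical model, Theorem B does not list the tempered modules, and we do not classify them here. We define temperedness by Casselman's condition on exponents. For $\mathrm{SL}(2,\R)$ this amounts to weak containment in the regular representation, by \cite{DCind,GE1}. We do not prove that equivalence in general.

Two tools replace the differential equations of the classical theory. The first is a contraction property: the highest weight vectors of $\mathcal O_q(K\backslash U)$ act like elements of the positive Weyl chamber of $G$. The second is tensoring with finite dimensional modules through the $R$-matrix, which reduces the analysis to two lower bounds for scalar spherical functions.

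\subsection*{Related works.}
The unitary dual of quantum $\mathrm{SL}(2,\R)$ is due to De Commer and Dzokou Talla \cite{DCDT}. For complex groups, the simple modules are classified in \cite{VY}, building on work of Joseph and Letzter. For the other groups, \cite{DC} shows that type I would follow from admissibility, and \cite{DCind} defines induction from $\mathcal O_q(K\backslash U)$. The general representation theory is described as unknown in \cite{GE3}, where a Mackey-type parametrization is suggested on the basis of \cite{GE2}.

Theorems A(iii) and B are analogues of theorems of Casselman \cite{CM} and Langlands \cite{Lan}, and several of our arguments have classical origins. Admissibility follows Godement's use of polynomial identities \cite{God}, and Proposition \ref{normed} is close to Lepowsky's proof of the subquotient theorem \cite{Lep}. The induction over Levi subgroups imitates Jacquet's argument for $p$-adic groups. Corollary \ref{kostant} is a weak substitute for Kostant's theorem on the spherical principal series \cite{Kos}. The existence half of Theorem B is the usual argument with exponents \cite{BW,Ev}. Proposition \ref{HC} is essentially due to Letzter \cite{Let03}; we include a proof adapted to our setting.

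\subsection*{Structure of the paper} Section 1 recalls the deformation and introduces its Levi subgroups. Section 2 contains the contraction property and the estimates on spherical functions. Induction and translation functors are defined in Section 3. Parts (i), (ii) and (iii) of Theorem A are proved in Sections 3, 4 and 5 respectively, and Theorem B in Section 6.

\section{The deformation and its Levi subgroups}

\subsection*{Conventions and notations}
Let $U$ be the simply connected compact form of $\fg_\C$. We write $(\alpha_i)_{i\in I}$ for its simple roots, $P$ for its weight lattice and $\varrho$ for the half sum of its positive roots. Let $(X,\tau)$ be the Satake diagram of $\fg$ and let $\Theta=-w_X\tau$. Let $\fa^*$ be the $(-1)$-eigenspace of $\Theta$ in $P\otimes\R$, let $\nu\mapsto\bar\nu$ be the orthogonal projection onto it, and put $\rho=\bar\varrho$. The restricted root system $\Sigma\subset \fa^*$ has Weyl group $W$, and its simple roots $(\beta_j)_{j\in D}$ are the distinct $\bar\alpha_i$ with $i\notin X$. In $\fa^*$, we write $\eta\le\eta'$ if $\eta'-\eta\in\sum_j\R_{\ge0}\beta_j$. The lattice
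$$\Lambda=\{\mu\in\fa^*:(\mu,\beta)/(\beta,\beta)\in\mathbb Z\text{ for all }\beta\in\Sigma\}$$
satisfies $2\Sigma\subset\Lambda\subset P$. It has a basis $(\varpi_j)_{j\in D}$ with $(\varpi_j,\beta_j)>0$ and $(\varpi_j,\beta_k)=0$ for $k\ne j$.

Let $\T=\Hom(\Lambda,\C^\times)$. For $\nu\in P\otimes\R$, define $q^\nu\in\T$ by $q^\nu(\mu)=q^{(\nu,\mu)}$. For $\lambda\in\T$, define $\Re\lambda\in\fa^*$ by $|\lambda(\mu)|=q^{-(\Re\lambda,\mu)}$. Thus $\Re(\lambda q^{-\nu})=\Re\lambda+\bar\nu$.

For $L\subset D$, let $I_L$ consist of $X$ and of the $i$ with $\bar\alpha_i\in\{\beta_j:j\in L\}$. Let $Q_L^+$ be the monoid generated by $(\alpha_i)_{i\in I_L}$, let $\preceq$ be the associated order on $P$, and let $\varrho_L$ be the half sum of the corresponding positive roots. Let $W_L\subset W$ be generated by the reflections in $(\beta_j)_{j\in L}$, and let $\Lambda_L^+$ be the set of $I_L$-dominant elements of $\Lambda$. We omit the index $L$ when $L=D$.

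The Hopf $\ast$-algebra $U_q(\mathfrak u)$ has the usual generators, with
$$\Delta E_i=E_i\otimes1+K_i\otimes E_i,\qquad \Delta F_i=F_i\otimes K_i^{-1}+1\otimes F_i,\qquad E_i^*=F_iK_i.$$
We adjoin to it the torus $T=\Hom(P,\C^\times)$ of grouplike elements, which contains the $K_\omega$. Let $\cU_L$ be generated by $T$ and the $E_i,F_i$ with $i\in I_L$. A $\cU_L$-module always means a finite dimensional sum of $T$-weight spaces with weights in $P$, endowed with an invariant inner product. The irreducible one of highest weight $\kappa$ is $V^L_\kappa$, with unit highest weight vector $v_\kappa$. For $L'\subset L$ we identify $V_\kappa^{L'}$ with $\cU_{L'}v_\kappa\subset V_\kappa^L$. On vectors of weights $\nu,\nu'$, the braiding $V\otimes V'\to V'\otimes V$ is
\begin{equation}\label{braid}
\check R(v\otimes v')=q^{-(\nu,\nu')}\Big(v'\otimes v+\sum_{0\neq\gamma\in Q_L^+}R_\gamma(v'\otimes v)\Big),
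\end{equation}
where $R_\gamma\in\cU^-_{-\gamma}\otimes\cU^+_\gamma$ does not depend on $L$; see \cite[Chapter 7]{Jan}.

The matrix coefficients $c_{\phi,v}:u\mapsto\phi(uv)$ of the $\cU_L$-modules span the Hopf $\ast$-algebra of a compact quantum group. On it, $\cU_L$ acts by $u\triangleright c_{\phi,v}=c_{\phi,uv}$. Let $\Phi$ be its Haar state and let $\Pi=K_{-2\varrho_L}$. For $c=c_{\langle w,\cdot\rangle,v}$ in an irreducible module $V$, the Schur relations \cite[Chapter 11]{KS} read
\begin{equation}\label{schur}
\Phi(cc^*)=\frac{\|w\|^2\langle v,\Pi v\rangle}{\Tr_V\Pi},\qquad \Phi(c^*c)=\frac{\langle w,\Pi^{-1}w\rangle\|v\|^2}{\Tr_V\Pi}.
\end{equation}

\subsection*{The coideal}
The algebra $U_q(\fk)$ is generated by the $E_i,F_i$ with $i\in X$, the $K_\omega$ with $\Theta\omega=\omega$, and elements
$$B_i=E_i+C_i\qquad(i\notin X).$$
Here $C_i$ has weight $\Theta\alpha_i$ and is a polynomial in the $F_k$ and $K_k^{\pm1}$ with $k\in X\cup\{i,\tau i\}$. Let $T_M=\{t\in T:t|_\Lambda=1\}$; it contains the above $K_\omega$. Let $\cK_L$ be generated by $T_M$, the $E_i,F_i$ with $i\in X$, and the $B_i$ with $i\in I_L\setminus X$. Note that $\cK_\emptyset$ is a Hopf subalgebra. We use two known facts.
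\begin{enumerate}[label=(K\arabic*)]
\item $U_q(\fk)$ is a $\ast$-subalgebra of $\cU$ with $\Delta U_q(\fk)\subset\cU\otimes U_q(\fk)$; see \cite{Let99,DCM} and \cite[\S5]{DC}. Applying this to the subdiagram $I_L$ shows that $\cK_L$ is a left coideal $\ast$-subalgebra of $\cU_L$.
\item $V_\mu$ has a non-zero $U_q(\fk)$-invariant vector if and only if $\mu\in\Lambda^+$. This is Letzter's Cartan--Helgason theorem \cite{Let00}, \cite[\S7]{Let02}.
\end{enumerate}

Letzter states (K2) for an indeterminate $q$, and it carries over as follows. The existence of an invariant vector is the vanishing of certain minors, so it persists when $q$ is specialized. Conversely, an invariant vector has a non-zero $v_\mu$-component by Lemma \ref{cyclic} below. This forces $\Theta\mu=-\mu$. If $\Theta\alpha_i=-\alpha_i$, it also forces $(\mu,\alpha_i^\vee)$ to be even, because $B_i$ is a Jacobi matrix with zero diagonal on the $\alpha_i$-string through $v_\mu$. These conditions define $\Lambda$ inside $P$.

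A $\cK_L$-module is \emph{integrable} if it is a sum of modules that embed into $\cU_L$-modules. It is then semisimple. The simple integrable $\cK$-modules are the \emph{$K_q$-types}. If $V$ is a $\cU_L$-module and $N$ is integrable, then $V\otimes N$ is integrable through $\Delta$.

\begin{lemma}\label{cyclic}
Let $v$ be a highest or lowest weight vector of $V=V^L_\kappa$ and let $N$ be integrable. Then $v\otimes N$ generates the $\cK_L$-module $V\otimes N$. A submodule of $V\otimes N$ all of whose elements have zero $v$-component is zero. For $L=D$, the same holds for $U_q(\fk)$.
\end{lemma}

\begin{proof}
Put $B_i=E_i$ for $i\in X$. For $i\in I_L$ we have $\Delta B_i-E_i\otimes1\in\cU_L^{\le0}\otimes\cK_L$. By induction on the height of weights, a lowest weight vector tensored with $N$ therefore generates $V\otimes N$. For a highest weight vector, use $\Delta B_i^*-F_iK_i\otimes1\in\cU_L^{\ge0}\otimes\cK_L$. For the second claim we may take $N$ finite dimensional and unitary. The submodule is then orthogonal to $v\otimes N$, hence to everything.
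\end{proof}

\begin{lemma}\label{spherical}
The module $V_\mu^L$ has non-zero $\cK_L$-invariants if and only if $\mu\in\Lambda_L^+$. They are then spanned by a vector $s_\mu$ whose weight components $s_\mu[\nu]$ vanish for $\nu\notin\Lambda$, with $s_\mu[\mu]=v_\mu$ and with non-zero lowest weight component.
\end{lemma}

\begin{proof}
Everything except existence follows from Lemma \ref{cyclic} and $T_M$-invariance. Let $\mu\in\Lambda^+$ and let $s\in V_\mu$ be $U_q(\fk)$-invariant. Since $\alpha_i-\Theta\alpha_i\in\Lambda$, the group $T_M$ normalizes $U_q(\fk)$. By uniqueness, $ts=t(\mu)s=s$ for $t\in T_M$. The projection of $s$ onto $V^L_\mu$ is then non-zero and $\cK_L$-invariant. Finally, if $\varpi\in\Lambda$ is orthogonal to $I_L$, then $V_\varpi^L$ is a trivial $\cK_L$-module. So $V^L_{\mu+\varpi}=V^L_\mu\otimes V^L_\varpi$ is isomorphic to $V^L_\mu$ over $\cK_L$, and every element of $\Lambda_L^+$ has the form $\mu+\varpi$.
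\end{proof}

\subsection*{Harish-Chandra modules}
Put $\phi_\mu=\langle s_\mu,\cdot\rangle$ and
$$\cB_L=\bigoplus_{\mu\in\Lambda_L^+}\cB_L(\mu),\qquad\cB_L(\mu)=\{c_{\phi_\mu,v}:v\in V_\mu^L\},\qquad a_\mu=c_{\phi_\mu,v_\mu}.$$
This is the $\ast$-algebra of matrix coefficients $c_{\phi,v}$ with $\phi$ invariant under $\cK_L$. In particular $\cB=\mathcal O_q(K\backslash U)$. The functional $\phi_\mu\otimes\phi_\kappa$ restricts to $\phi_{\mu+\kappa}$ on the Cartan component, so
\begin{equation}\label{mult}
a_\mu a_\kappa=a_{\mu+\kappa},\qquad\|s_{\mu+\kappa}\|\le\|s_\mu\|\,\|s_\kappa\|.
\end{equation}
If $\varpi\in\Lambda$ is orthogonal to $I_L$, then $a_\varpi$ is a central unitary of $\cB_L$.

For $L'\subset L$, the restriction $\cB_L\to\cB_{L'}$ is onto. Indeed its image is stable under $\cU_{L'}$ and $\ast$, and contains the $a_\mu$ with $\mu\in\Lambda_L^+$, hence also those with $\mu\in\Lambda_{L'}^+$. Restriction to $T$ identifies $\cB_\emptyset$ with the group algebra $\C[\Lambda]$. For $b\in\cB_L$ and $\lambda\in\T$ we put
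$$b(\lambda)=b|_T(q^\rho\lambda),\qquad\text{so that}\qquad|a_\mu(\lambda)|=q^{(\rho-\Re\lambda,\mu)}.$$
We write $\C_\lambda$ for the $\cB_L$-module given by $b\mapsto b(\lambda)$.

\begin{definition}
An $L$-module is an integrable $\cK_L$-module $\cV$ with a $\cB_L$-module structure such that the action $\cB_L\otimes\cV\to\cV$ is $\cK_L$-linear. It is admissible if its $\cK_L$-isotypical components are finite dimensional.
\end{definition}

The $D$-modules are the $(\fg,K)_q$-modules of \cite[\S3]{DC}, because adjoining $T_M$ changes nothing. Indeed, the $U_q(\fk)$-endomorphisms of a $\cU$-module $V$ are the invariants in the tensor product of a dual of $V$ with $V$. These are $T_M$-fixed, so $T_M$ acts on $V$ through the bicommutant of $U_q(\fk)$, which is its image. For $\mathrm{SL}(2,\R)$, the group $T_M$ is generated by the element $(-1)_q$ of \cite{GE1}.

A finitely generated $L$-module has countable dimension. By Dixmier's form of Schur's lemma, the endomorphisms of a simple one are therefore scalars. If $\varpi\in\Lambda$ is orthogonal to $I_L$, then $(a_\varpi\otimes\mathrm{id})\Delta$ is the identity on $\cK_L$, so $a_\varpi$ acts on every $L$-module as an endomorphism. In particular, the simple $\emptyset$-modules are the $\delta\otimes\C_\lambda$ with $\delta$ a simple integrable $\cK_\emptyset$-module.

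\section{Spherical functions}

Let $\cZ_L\subset\cB_L$ be the subalgebra of $\cK_L$-invariants for $\triangleright$. It has the basis $z_\mu=c_{\phi_\mu,s_\mu}$, $\mu\in\Lambda_L^+$, and
\begin{equation}\label{zmu}
z_\mu(\lambda)=\sum_{\nu}\|s_\mu[\nu]\|^2\,q^{(\rho,\nu)}\lambda(\nu).
\end{equation}
Right multiplication by an element of $\cZ_L$ is an endomorphism of the $L$-module $\cB_L$.

\begin{proposition}\label{HC}
The map $z\mapsto z(\cdot)$ is an isomorphism from $\cZ_L$ onto the algebra of $W_L$-invariant regular functions on $\T$.
\end{proposition}

\begin{proof}
By the triangularity of \eqref{zmu}, it suffices to prove invariance. By restriction we may assume $L=\{j\}$. Then $\cZ_L$ is generated by the $a_{\pm\varpi_k}$ with $k\ne j$, which are invariant, and by $z_\varpi$ with $\varpi=\varpi_j$.

The weights of $s_\varpi$ lie in $\Lambda\cap(\varpi-\R_{\ge0}\beta_j)$. The lowest one has the same length as $\varpi$, so it is the reflection $\varpi'$ of $\varpi$. The only possible intermediate weight is the midpoint, which is $W_L$-fixed. So we must show that $c=\|s_\varpi[\varpi']\|^2$ equals $q^{(\rho,\varpi-\varpi')}$.

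Let $\cU_L$ act on the dual of $V_\varpi^L$ through $S^{-1}$. This module is $V^L_{-\varpi'}$, with invariant norm $\|\langle w,\cdot\rangle\|^2=\langle w,K_{2\varrho}w\rangle$. The vector $\phi_\varpi$ is invariant, since for $u\in\cK_L$,
$$\phi_\varpi(S^{-1}(u)v)=\phi_\varpi(u_{(2)}S^{-1}(u_{(1)})v)=\epsilon(u)\phi_\varpi(v).$$
As $\varpi+\varpi'$ is orthogonal to $I_L$, the ratio of the squared norms of the lowest and highest components of $\phi_\varpi$ is again $c$. Thus $c=q^{2(\rho,\varpi)}/(q^{2(\rho,\varpi')}c)$.
\end{proof}

\subsection*{The contraction property}
For $\mu\in\Lambda_L^+$, put $L(\mu)=\{j\in L:(\mu,\beta_j)=0\}$ and let $\fn_\mu$ be the kernel of $\cB_L\to\cB_{L(\mu)}$.

\begin{proposition}\label{contraction}
Let $a=a_\mu$. There is $\vartheta<1$ with the following property. For each $n\in\fn_\mu$ there are an integer $d$ and scalars $c_i(k)=O(\vartheta^k)$ such that
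$$a^kn=\sum_{0\le i<d}c_i(k)\,a^i\,n\,a^{k-i}\qquad(k\ge d).$$
\end{proposition}

\begin{proof}
Let $b=c_{\phi_\kappa,w}$, where $w\ne0$ has weight $\nu$. We call $\gamma=\kappa-\nu$ the depth of $b$. Both $ab$ and $ba$ have weight $\mu+\nu$ and lie in $\bigoplus_{\kappa'\preceq\kappa+\mu}\cB_L(\kappa')$. Let $b'$ be the $\cB_L(\kappa+\mu)$-component of $ba$. It is non-zero, because an element of $\cU_L^+$ sending $w$ to $v_\kappa$ sends $ba$ to $a_{\kappa+\mu}$.

Multiplication, and multiplication preceded by $\check R$, give two $\cU_L$-linear maps $V^L_\mu\otimes V^L_\kappa\to\cB_L(\kappa+\mu)$. They are proportional. Evaluating them at $v_\mu\otimes v_\kappa$ and $v_\mu\otimes w$ with \eqref{braid}, we find that the $\cB_L(\kappa+\mu)$-component of $ab$ is $q^{(\mu,\gamma)}b'$.

Let $\mathsf l$ and $\mathsf r$ be left and right multiplication by $a$. These operators commute and do not increase depth, and $\mathsf l-q^{(\mu,\gamma)}\mathsf r$ maps depth $\gamma$ to strictly smaller depths. Hence every element of $\cB_L$ is killed by a product of operators $\mathsf l-q^{(\mu,\gamma)}\mathsf r$ with $\gamma\in Q_L^+$.

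We claim that $\mathsf l-\mathsf r$ is injective on $\fn_\mu$. Let $b=\sum_\kappa b_\kappa\in\fn_\mu$ have weight $\nu$ and commute with $a$, where $b_\kappa\in\cB_L(\kappa)$. If $\kappa$ is maximal among the indices with $b_\kappa\neq0$, the $\cB_L(\kappa+\mu)$-component of $ab-ba$ shows that $(\mu,\kappa-\nu)=0$. This means that $\kappa-\nu\in Q^+_{L(\mu)}$. The same then holds for the other indices, as each lies between $\nu$ and a maximal one. So every $b_\kappa$ equals $c_{\phi_\kappa,w_\kappa}$ with $w_\kappa\in V_\kappa^{L(\mu)}$. The restrictions of these coefficients to $\cU_{L(\mu)}$ are non-zero and belong to inequivalent modules. Hence $b=0$.

Thus $n$ is killed by a product $\prod_{i=1}^d(\mathsf l-q^{m_i}\mathsf r)$ with all $m_i\ge m$, where $m$ is the least positive value of $(\mu,\cdot)$ on $Q_L^+$. Let $\sum_{i<d}c_i(k)x^i$ be the remainder of $x^k$ modulo $\prod_i(x-q^{m_i})$. Then $c_i(k)=O(k^dq^{mk})$ and $\mathsf l^kn=\sum_ic_i(k)\mathsf l^i\mathsf r^{k-i}n$. We take $\vartheta=q^{m/2}$.
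\end{proof}

\subsection*{Two lower bounds}

\begin{proposition}\label{lower1}
Let $\mu\in\Lambda_L^+$. The sequence $\|s_{k\mu}\|$ is bounded. There is $R>0$ such that $|z_{k\mu}(\lambda)|\ge\frac12|a_\mu(\lambda)|^k$ for all $k$, provided that $(\Re\lambda,\beta_j)\ge R$ for all $j\in L$.
\end{proposition}

\begin{proof}
Let $a=a_\mu$ and $m_k=\max_{i\le k}\|a^i\|$, for the operator norm on $L^2(\Phi)$. The element $n=aa^*-1$ lies in $\fn_\mu$. By Proposition \ref{contraction},
$$\|a^{k+1}\|^2=\|a^k(1+n)a^{*k}\|\le m_k^2\,(1+O(\vartheta^k)).$$
Hence $m_k$ is bounded, and so is $\Phi(a^ka^{*k})$. By \eqref{schur} and comparison with a Verma module,
$$\frac{\|s_{k\mu}\|^2}{\Phi(a^ka^{*k})}=q^{2(\varrho_L,k\mu)}\Tr_{V^L_{k\mu}}\Pi\le\prod_{\alpha}\big(1-q^{2(\varrho_L,\alpha)}\big)^{-1},$$
where $\alpha$ runs over the positive roots of $I_L$. This proves the first claim.

In formula \eqref{zmu} for $z_{k\mu}$, the term of weight $k\mu$ is $a_\mu(\lambda)^k$. Relative to it, the term of weight $\nu$ has modulus $\|s_{k\mu}[\nu]\|^2q^{(\Re\lambda-\rho,k\mu-\nu)}$. For $\nu\neq k\mu$, the difference $k\mu-\nu$ is a non-empty sum of roots $\beta_j$ with $j\in L$. The second claim follows.
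\end{proof}

Let $\Lambda_L^0$ be the intersection of $\Lambda_L^+$ with the span of $(\beta_j)_{j\in L}$.

\begin{proposition}\label{lower2}
If $L\ne\emptyset$, there is no $\lambda\in\T$ such that $|z_\mu(\lambda)|^{1/|\mu|}\to0$ as $\mu\to\infty$ in $\Lambda_L^0$.
\end{proposition}

\begin{proof}
Endow $\cB_L$ with the inner product $\Phi(b^*b')$. The projection $e$ onto $\cZ_L$ along the other isotypical components is orthogonal, and it commutes with right multiplication by $\cZ_L$. So on $\cZ_L$, multiplication by $z$ is bounded and its adjoint is multiplication by $z^\dagger=e(z^*)$. The span of the $z_\mu$ with $\mu\in\Lambda_L^0$ is a subalgebra stable under $\dagger$. It has the orthonormal basis $u_\mu=z_\mu/\Phi(z_\mu^*z_\mu)^{1/2}$.

By \eqref{schur}, \eqref{mult} and \eqref{zmu}, we have $\Phi(z_\mu^*z_\mu)\ge C^{-|\mu|}$ and $|u_\mu(t)|\le C^{|\mu|}$, locally uniformly in $t\in\T$. If $\lambda$ were as in the statement, then
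$$F(t)=\sum_{\mu\in\Lambda_L^0}\overline{u_\mu(\lambda)}\,u_\mu(t)$$
would be holomorphic on $\T$. Let $z=z_\kappa$ with $0\ne\kappa\in\Lambda_L^0$. Its matrix in the basis $(u_\mu)$ is bounded and vanishes outside a band around the diagonal. We may therefore rearrange the sum:
$$z(t)F(t)=\sum_\mu\overline{(z^\dagger u_\mu)(\lambda)}\,u_\mu(t)=\overline{z^\dagger(\lambda)}\,F(t).$$
Since $z(\cdot)$ is not constant, $F=0$. But $F(\lambda)\ge|u_0(\lambda)|^2=1$.
\end{proof}

\section{Induction and translation}

\subsection*{Parabolic induction}
For an $L$-module $\cY$, put
$$\Ind_L\cY=\bigoplus_\sigma\sigma\otimes\Hom_{\cK_L}(\sigma,\cY),$$
where $\sigma$ runs over the $K_q$-types, and let $\ev:\Ind_L\cY\to\cY$ be the evaluation map. For an integrable $\cK$-module $N$, composition with $\ev$ identifies $\Hom_\cK(N,\Ind_L\cY)$ with $\Hom_{\cK_L}(N,\cY)$. So there is a unique $D$-module structure on $\Ind_L\cY$ for which $\ev$ is $\cB$-linear. This module is admissible if $\cY$ is. It is non-zero if $\cY$ is, because every $\cU_L$-module embeds into a $\cU$-module. We put
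$$\Ind_q(\delta,\lambda)=\Ind_\emptyset(\delta\otimes\C_\lambda).$$
For $\mathrm{SL}(2,\R)$ this is the principal series of \cite{GE1}, with the same normalization.

For $L'\subset L$ and an $L$-module $\cV$, the \emph{Jacquet module} $J_{L'}\cV=\cB_{L'}\otimes_{\cB_L}\cV$ is an $L'$-module. It is a quotient of $\cV$, and is finitely generated if $\cV$ is. For a $D$-module $\cV$ we have the Frobenius reciprocity
\begin{equation}\label{frob}
\Hom(\cV,\Ind_L\cY)=\Hom(J_L\cV,\cY).
\end{equation}
In the same way, a $\cB_L$-module $N$ gives an $L$-module $I_L(N)=\bigoplus_\sigma\sigma\otimes\Hom_\C(\sigma,N)$, where $\sigma$ now runs over the simple integrable $\cK_L$-modules. The functor $I_L$ is exact and right adjoint to the forgetful functor.

\subsection*{Translation}
Let $V$ be a $\cU_L$-module and $N$ a $\cB_L$-module. We let $\cB_L$ act on $V\otimes N$ by
$$\cB_L\otimes V\otimes N\xrightarrow{\ \check R\otimes1\ }V\otimes\cB_L\otimes N\longrightarrow V\otimes N.$$
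By naturality of $\check R$ and the hexagon identities, this is an action, it is natural in $V$, and it is compatible with tensor products in $V$. If $\cV$ is an $L$-module, then so is $V\otimes\cV$. The functor $V^*\otimes-$ is left adjoint to $V\otimes-$.

Formula \eqref{braid} has three consequences. First, if $v$ has weight $\nu$, then
\begin{equation}\label{atensor}
a_\mu(v\otimes x)=q^{-(\mu,\nu)}\,v\otimes a_\mu x.
\end{equation}
Second, $V\otimes\C_\lambda$ has a composition series with factors $\C_{\lambda q^{-\nu}}$, where $\nu$ runs over the weights of $V$.

Third, let $V$ be a $\cU$-module, let $\cY$ be an $L$-module and let $\varpi=\sum_{j\notin L}\varpi_j$. Denote by $V^m$ the $\cU_L$-module formed by the weights $\nu$ of $V$ with $(\nu,\varpi)=m$. The subspaces $\bigoplus_{m'\le m}V^{m'}\otimes\cY$ are stable under $\cB$ and $\cK_L$, and the successive quotients are the $L$-modules $V^m\otimes\cY$. We call this the \emph{$L$-filtration} of $V\otimes\cY$. For $V=V_\kappa$, its top quotient is $V_\kappa^L\otimes\cY$.

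For an $L$-module $\cV$ and a $\cU_L$-module $V$, the space
$$\cV[V]=(V\otimes\cV)^{\cK_L}\cong\Hom_{\cK_L}(V^*,\cV)$$
is a $\cZ_L$-module. The image of the map $V^*\to\cV$ attached to $f\in\cV[V]$ is the $\cK_L$-submodule spanned by the right legs of $f$. We say that $\lambda\in\T$ \emph{occurs} in a finite dimensional $\cZ_L$-module if $z\mapsto z(\lambda)$ is one of its eigencharacters. By Proposition \ref{HC}, every eigencharacter has this form, and it determines $\lambda$ up to $W_L$.

\begin{lemma}\label{lift}
Let $N$ be a finite dimensional integrable $\cK$-module. Let $\kappa\in P$ be dominant, with $(\kappa,\alpha_i)$ large enough for all $i\notin X$. Then the projection $(V_\kappa\otimes N)^\cK\to(V_\kappa^\emptyset\otimes N)^{\cK_\emptyset}$ is bijective.
\end{lemma}

\begin{proof}
It is injective by Lemma \ref{cyclic}. Adding a direct summand, we may assume that $N$ is a $\cU$-module. By Lemma \ref{spherical}, the two dimensions are
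$$\sum_{\mu\in\Lambda^+}[V_\kappa\otimes N:V_\mu]\qquad\text{and}\qquad\sum_{\mu\in\Lambda}[V^\emptyset_\kappa\otimes N:V^\emptyset_\mu].$$
These multiplicities are the classical ones. By \cite{PRV}, they are the dimensions of the spaces of vectors of weight $\mu-\kappa$ in $N$ killed by $E_i^{(\kappa,\alpha_i^\vee)+1}$, for $i\in I$ and for $i\in X$ respectively. Under our hypothesis the conditions with $i\notin X$ are empty, and every $\mu\in\Lambda$ such that $\mu-\kappa$ is a weight of $N$ is dominant.
\end{proof}

\begin{proof}[Proof of Theorem A(i)]
Let $V$ be a $\cU$-module and let $\cP_V=\cB\otimes V$, with $\cB$ acting by left multiplication. Then $\Hom(\cP_V,\cV)=\Hom_\cK(V,\cV)$ for every $D$-module $\cV$. The algebra $\End(\cP_V)$ acts on $\Hom(\cP_V,\Ind_q(\delta,\lambda))=\Hom_{\cK_\emptyset}(V,\delta)$ through
$$J_\emptyset:\End(\cP_V)\longrightarrow\C[\Lambda]\otimes\End_{\cK_\emptyset}(V),$$
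followed by evaluation at $\lambda$. Let $\mu\in\Lambda^+$ be far from the walls. The space $\Hom_\cK(V,\cB(\mu)\otimes V)$ has the same dimension as $\End_{\cK_\emptyset}(V)$, by duality, braiding and Lemma \ref{lift}. Its images under $J_\emptyset$ involve only weights $\preceq\mu$, and taking the coefficient of $\mu$ is injective by Lemma \ref{cyclic}.

So the determinant of $J_\emptyset$ on this space is a non-zero regular function on $\T$. Where it does not vanish, $\Hom(\cP_V,\Ind_q(\delta,\lambda))$ is zero or simple over $\End(\cP_V)$. Suppose that this holds for all $V$. Then a non-zero submodule of $\Ind_q(\delta,\lambda)$ contains the image of every $\cK$-linear map from a sufficiently large $V$, so it is the whole module.
\end{proof}

\section{Admissibility}

\begin{lemma}\label{faithful}
Let $\sigma$ be a finite dimensional integrable $\cK_L$-module. The kernel of the restriction $\cB_L\otimes\sigma\to\C[\Lambda]\otimes\sigma$ contains no non-zero $\cK_L$-submodule.
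\end{lemma}

\begin{proof}
Let $N$ be a non-zero finite dimensional submodule of the kernel. Choose $\mu$ maximal such that the projection $N_\mu$ of $N$ to $\cB_L(\mu)\otimes\sigma$ is non-zero. The coefficient of $\mu$ in $\C[\Lambda]\otimes\sigma$ is the $v_\mu$-component of this projection. It vanishes, so $N_\mu=0$ by Lemma \ref{cyclic}, a contradiction.
\end{proof}

\begin{theorem}\label{admissible}
If $\cV$ is a simple $L$-module and $\sigma$ a simple integrable $\cK_L$-module, then $\dim\Hom_{\cK_L}(\sigma,\cV)\le\dim\sigma$.
\end{theorem}

\begin{proof}
Let $d=\dim\sigma$. The $L$-module $\cP_\sigma=\cB_L\otimes\sigma$ is projective, so $\Hom_{\cK_L}(\sigma,\cV)=\Hom(\cP_\sigma,\cV)$ is zero or simple over $H=\End(\cP_\sigma)^{\mathrm{op}}$. By Lemma \ref{faithful}, the functor $J_\emptyset$ embeds $\End(\cP_\sigma)$ into the $d\times d$ matrices over $\C[\Lambda]$. By the Amitsur--Levitzki theorem, $H$ satisfies the standard identity of degree $2d$, which fails for matrices of size $d+1$. As $H$ has countable dimension, Schur's lemma and the density theorem give the bound.
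\end{proof}

\begin{proof}[Proof of Theorem A(ii)]
It remains to consider an irreducible representation $\mathcal H$ of $C_q^*(G)$. Let $p\in R_q(K)$ be a minimal projection of type $\sigma$. Then $\cP_\sigma=R_q(\fg,K)p$ and $H=pR_q(\fg,K)p$. The image of $H$ is strongly dense in the bounded operators on $p\mathcal H$. The standard identity is multilinear, so it passes to the strong closure one variable at a time. Hence $\dim p\mathcal H\le\dim\sigma$. The dense subalgebra $R_q(\fg,K)=\cB R_q(K)$ therefore acts by operators of finite rank.
\end{proof}

An admissible $L$-module is called \emph{normable} if it has a norm for which the elements of $\cB_L$ and the isotypical projections are bounded. Its submodules are then closed, so its subquotients are normable.

If $\cV$ is normable, then so is $V\otimes\cV$. Indeed, $\cB_L$ acts on it by matrices with entries in $\cB_L$. Moreover, each isotypical projection of $V\otimes\cV$ factors through the projection onto finitely many isotypical components of $\cV$.

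\begin{proposition}\label{normed}
Every simple $L$-module is normable.
\end{proposition}

\begin{proof}
We first treat $I_L(\C_\lambda)$. For a $\cU_L$-module $V$ and a linear form $\eta$ on $V$, let $f_\eta:V\to I_L(\C_\lambda)$ be the $\cK_L$-linear map with $\ev f_\eta=\eta$. Put
$$\|x\|=\inf\{\|\eta\|\,\|w\|:x=f_\eta(w)\}.$$
Taking direct sums shows that this is a seminorm, and the isotypical projections are contractions. If $x$ is isotypical of type $\sigma$ and $u\in\cK_L$, then $|\ev(ux)|\le\|u|_\sigma\|\,\|x\|$. So the seminorm is a norm. Let $t\in T$ extend $q^\rho\lambda$. For $b=c_{\phi,v}\in\cB_L$ we have $bf_\eta(w)=f_{\phi t\otimes\eta}(v\otimes w)$, so $b$ has norm at most $\|\phi t\|\,\|v\|$.

Now let $\cV$ be simple, and choose $V$ with $\cV[V]\ne0$. By Theorem \ref{admissible} this space is finite dimensional, so it contains a non-zero vector killed by a maximal ideal $\fm$ of $\cZ_L$. This vector defines a morphism $\cB_L/\cB_L\fm\to V\otimes\cV$. By adjunction we get a surjection from $\cP=V^*\otimes\cB_L$ onto $\cV$ which kills $\cP\fm$.

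By Lemma \ref{faithful}, $\cP$ embeds into $\cP'=V^*\otimes I_L(\C[\Lambda])$. The embedding is $\cZ_L$-linear if $\cZ_L$ acts on $\cP'$ through $\C[\Lambda]$. The isotypical components of $\cP'$ are finitely generated over $\C[\Lambda]$, hence over $\cZ_L$ by Proposition \ref{HC}. Let $\sigma$ be a type of $\cV$. By the Artin--Rees lemma, for large $n$ the $\sigma$-component of $\cP\cap\cP'\fm^n$ lies in $\cP\fm$. So the image of $\cP\cap\cP'\fm^n$ in $\cV$ is a proper submodule, that is, zero.

Hence $\cV$ is a subquotient of $\cP'/\cP'\fm^n$. This module has a finite filtration with quotients of the form $V^*\otimes I_L(\C_\lambda)$, and $\cV$ is a subquotient of one of them.
\end{proof}

\section{The subrepresentation theorem}

\begin{definition}
An \emph{exponent} of an $L$-module $\cV$ is an element $\lambda\in\T$ for which there is a non-zero $\cB_L$-linear map $\cV\to\C_\lambda$. The set of exponents is denoted by $\Exp\cV$.
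\end{definition}

\begin{lemma}\label{finite}
If $\cV$ is simple, then $\Exp\cV$ is finite.
\end{lemma}

\begin{proof}
Choose $V$ with $\cV[V]\neq0$, and let $\ell:\cV\to\C_\lambda$ be non-zero. Every non-zero $\cK_L$-submodule generates $\cV$ over $\cB_L$, so $\ell$ does not vanish on it. Hence the $\cZ_L$-linear map $1\otimes\ell:\cV[V]\to V\otimes\C_\lambda$ is non-zero. Thus $\lambda q^{-\nu}$ occurs in $\cV[V]$ for some weight $\nu$ of $V$. This leaves finitely many possibilities for $\lambda$.
\end{proof}

Let $\cV$ be a normable $L$-module with a chosen norm, and let $\mu\in\Lambda_L^+$. We define the growth rates
$$r_\mu(x)=\limsup_{k\to\infty}\|a_\mu^kx\|^{1/k},\qquad r_\mu(\cV)=\sup_{x\in\cV}r_\mu(x)\le\|a_\mu\|.$$
By \eqref{atensor},
\begin{equation}\label{rtensor}
r_\mu(V^L_\kappa\otimes\cV)\le q^{-(\kappa,\mu)}r_\mu(\cV).
\end{equation}
Growth rates are related to spherical functions as follows. Let $x$ be a $\cK_L$-invariant vector of some $L$-module, with $zx=z(\lambda)x$ for all $z\in\cZ_L$. Let $e$ denote the projection onto invariants. The map $b\mapsto bx$ is $\cK_L$-linear and $ev_\mu=\|s_\mu\|^{-2}s_\mu$, so
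\begin{equation}\label{coef}
e(a_\mu x)=\|s_\mu\|^{-2}z_\mu(\lambda)\,x.
\end{equation}

\begin{theorem}\label{growth}
Let $\cV$ be a simple $L$-module. Then $\Exp\cV\ne\emptyset$, and for all $\mu\in\Lambda_L^+$,
\begin{equation}\label{bound}
r_\mu(\cV)\le\max_{\lambda\in\Exp\cV}|a_\mu(\lambda)|.
\end{equation}
\end{theorem}

\begin{proof}
We use induction on $L$, the case $L=\emptyset$ being clear.

\emph{Step 1: \eqref{bound} holds if $L(\mu)\ne L$, an empty maximum being $0$.} Let $a=a_\mu$ and $p=\prod_{\lambda\in\Exp\cV}(a-a(\lambda))$. Both act as endomorphisms of $N=J_{L(\mu)}\cV=\cV/\fn_\mu\cV$. We claim that $p$ is locally nilpotent on $N$.

Otherwise $N[p^{-1}]$ is non-zero and finitely generated over the algebra generated by $\cB_{L(\mu)}$, $\cK_{L(\mu)}$ and $p^{-1}$. So it has a simple quotient $N'$. By Schur's lemma, $a$ acts on $N'$ as a scalar, which differs from all the $a(\lambda)$ with $\lambda\in\Exp\cV$. Then $N'$ is a simple $L(\mu)$-module and a quotient of $N$. By induction it has an exponent $\lambda$. This is an exponent of $\cV$, and $a$ acts on $N'$ by $a(\lambda)$, a contradiction.

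So for each $x\in\cV$ we have $p^mx\in\fn_\mu\cV$ for some $m$. Proposition \ref{contraction} gives $r_\mu(ny)\le\vartheta\,r_\mu(y)$ for $n\in\fn_\mu$ and $y\in\cV$. Hence $r_\mu(p^mx)\le\vartheta\,r_\mu(\cV)$. For $c\in\C$, the recurrence $a^{k+1}y=c\,a^ky+a^k(a-c)y$ gives $r_\mu(y)\le\max(|c|,r_\mu((a-c)y))$. Applying this to each factor of $p^m$, we get
$$r_\mu(\cV)\le\max\Big(\max_{\lambda\in\Exp\cV}|a(\lambda)|,\ \vartheta\,r_\mu(\cV)\Big).$$
Since $r_\mu(\cV)$ is finite and $\vartheta<1$, this proves \eqref{bound}.

\emph{Step 2: $\Exp\cV\neq\emptyset$.} Suppose the contrary. Then $r_{\varpi_j}(\cV)=0$ for all $j\in L$. Choose an irreducible $V$ and a non-zero eigenvector $x\in\cV[V]$ of $\cZ_L$, with eigencharacter given by $\lambda$. By \eqref{rtensor}, $r_{\varpi_j}(x)=0$ for all $j\in L$.

Let $\mu=\sum_{j\in D}k_j\varpi_j\in\Lambda_L^0$. There are constants $c,C>0$, independent of $\mu$, such that $k_j\ge c|\mu|$ for some $j\in L$ and
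$$\|a_\mu x\|\le C^{|\mu|}\,\|a_{\varpi_j}^{k_j}x\|.$$
Thus $\|a_\mu x\|^{1/|\mu|}\to0$. By \eqref{coef} and \eqref{mult}, $|z_\mu(\lambda)|^{1/|\mu|}\to0$ on $\Lambda_L^0$. This contradicts Proposition \ref{lower2}.

Finally, if $L(\mu)=L$, then $a_\mu$ acts on $\cV$ as a scalar. This scalar is $a_\mu(\lambda)$ for any exponent $\lambda$, so \eqref{bound} holds again.
\end{proof}

\begin{proof}[Proof of Theorem A(iii)]
Let $\cV$ be a simple $D$-module. By Theorem \ref{growth}, the finitely generated module $J_\emptyset\cV$ is non-zero. So it has a simple quotient $\delta\otimes\C_\lambda$. By \eqref{frob} there is a non-zero morphism $\cV\to\Ind_q(\delta,\lambda)$, and it is injective.
\end{proof}

\begin{corollary}\label{kostant}
Let $\mu\in\Lambda_L^+$ and let $R$ be as in Proposition \ref{lower1}. Let $\cV$ be a simple $L$-module. Suppose that $\lambda$ occurs in $\cV[V_\kappa^L]$ and that $(\Re\lambda,\beta_j)\ge R$ for all $j\in L$. Then $\cV$ has an exponent $\lambda'$ with
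$$(\Re\lambda,\mu)\le(\Re\lambda'+\bar\kappa,\mu).$$
\end{corollary}

\begin{proof}
Let $x$ be an eigenvector for $\lambda$. By \eqref{coef} and Proposition \ref{lower1}, $r_\mu(x)\ge|a_\mu(\lambda)|$. Now apply \eqref{rtensor} and \eqref{bound}.
\end{proof}

\section{The Langlands classification}

\begin{definition}\label{datum}
Let $\nu\in\fa^*$ be orthogonal to $\beta_j$ for all $j\in L$. A simple $L$-module $\cY$ is \emph{tempered modulo the center}, with parameter $\nu$, if
$$\Re\lambda\in\nu-\sum_{j\in L}\R_{\ge0}\beta_j\qquad\text{for all }\lambda\in\Exp\cY.$$
If moreover $(\nu,\beta_j)>0$ for all $j\notin L$, we call $(L,\cY)$ a \emph{Langlands datum}. A simple $D$-module $\cY$ is \emph{tempered} if $(D,\cY)$ is a Langlands datum.
\end{definition}

Since $\Exp\cY\ne\emptyset$, the module $\cY$ determines $\nu$. We shall use Langlands' lemma \cite[IV.6]{BW}: every $\eta\in\fa^*$ can be written, for a unique $L$ and in a unique way, as
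\begin{equation}\label{retract}
\eta=\eta^0-\sum_{j\in L}c_j\beta_j,\qquad c_j\ge0,\qquad\eta^0\in\sum_{j\notin L}\R_{>0}\varpi_j,
\end{equation}
and $\eta\le\eta'$ implies $\eta^0\le\eta'^0$.

\subsection*{Exponents of induced modules}
The next lemma turns exponents into eigencharacters. Corollary \ref{kostant} goes in the opposite direction.

\begin{lemma}\label{eigen}
Let $\cV$ be an admissible $D$-module and let $\ell:\cV\to\C_\lambda$ be $\cB$-linear and non-zero on a $\cK_\emptyset$-submodule $N$. There are dominant weights $\kappa$, with $\min_j(\kappa,\beta_j)$ arbitrarily large, and vectors $f\in\cV[V_\kappa]$ such that the $v_\kappa$-component of $f$ lies in $N$ and $\lambda q^{-\kappa}$ occurs in $\cZ f$.
\end{lemma}

\begin{proof}
Let $\delta\subset N$ be a simple $\cK_\emptyset$-submodule with $\ell|_\delta\ne0$. There are an $X$-dominant weight $\kappa$ and a non-zero invariant $f_0\in V_\kappa^\emptyset\otimes\delta$. Its right legs span $\delta$, so $(1\otimes\ell)f_0\neq0$. Adding a multiple of $\sum_j\varpi_j$ to $\kappa$ does not change $V^\emptyset_\kappa$ as a $\cK_\emptyset$-module. We may therefore apply Lemma \ref{lift} to the $\cK$-module generated by $\delta$, and lift $f_0$ to some $f\in\cV[V_\kappa]$.

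The image of $f$ in the top quotient $V_\kappa^\emptyset\otimes\C_\lambda$ of the $\emptyset$-filtration of $V_\kappa\otimes\C_\lambda$ is non-zero. All composition factors of this quotient are $\C_{\lambda q^{-\kappa}}$, because the roots in $X$ are orthogonal to $\Lambda$.
\end{proof}

In the next two statements, $(L,\cY)$ is a Langlands datum with parameter $\nu$, and $\varpi=\sum_{j\notin L}\varpi_j$. Every non-zero submodule of $\Ind_L\cY$ is mapped onto $\cY$ by $\ev$.

\begin{proposition}\label{key}
Let $\cV\subset\Ind_L\cY$ be a submodule and let $\ell:\cV\to\C_\lambda$ be a non-zero $\cB$-linear map. Then $\Re\lambda\le\nu$. If $(\Re\lambda,\varpi)\ge(\nu,\varpi)$, then $\ell$ vanishes on $\cV\cap\ker\ev$.
\end{proposition}

\begin{proof}
Put $N=\cV\cap\ker\ev$ if $\ell$ does not vanish on this space, and $N=\cV$ otherwise. Let $R$ be a constant which works in Corollary \ref{kostant} for $L$ and for each of the weights $\varpi_j$ ($j\in D$) and $-\varpi_j$ ($j\notin L$). Take $\kappa$ and $f$ as in Lemma \ref{eigen}, with $(\Re\lambda+\bar\kappa,\beta)\ge R$ for every positive $\beta\in\Sigma$.

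The map $1\otimes\ev$ is a $\cZ$-linear embedding of $\cV[V_\kappa]$ into $(V_\kappa\otimes\cY)^{\cK_L}$. By the $L$-filtration, the character $\lambda q^{-\kappa}$ of $\cZ$ then appears in $\cY[V^L_{\kappa'}]$ for some $\cU_L$-constituent $V^L_{\kappa'}$ of $V_\kappa$.

If $N\subset\ker\ev$, then the $v_\kappa$-component of $(1\otimes\ev)f$ is zero. By Lemma \ref{cyclic}, its image in the top quotient $V^L_\kappa\otimes\cY$ is zero, and the same holds for all of $\cZ f$. In that case we can therefore take $\kappa'$ with
\begin{equation}\label{strict}
(\kappa',\varpi)<(\kappa,\varpi).
\end{equation}

By Proposition \ref{HC}, there are $\lambda'$ occurring in the $\cZ_L$-module $\cY[V^L_{\kappa'}]$ and $w\in W$ such that $w\lambda'=\lambda q^{-\kappa}$. Changing $\lambda'$ by an element of $W_L$, we may assume that $w\beta_j$ is positive for all $j\in L$. Then $(\Re\lambda',\beta_j)\ge R$ for $j\in L$. Corollary \ref{kostant} and the hypothesis on $\cY$ give $(\Re\lambda',\mu)\le(\nu+\bar\kappa',\mu)$ for each of the above weights $\mu$. This means that
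$$\Re\lambda'\in\nu+\bar\kappa'-\sum_{j\in L}\R_{\ge0}\beta_j.$$
We apply $w$. The restricted weights of $V_\kappa$ are stable under $W$, so $w\bar\kappa'\le\bar\kappa$. Also $w\nu\le\nu$, because $\nu$ is dominant. Hence
$$\Re\lambda+\bar\kappa=w\Re\lambda'\le w\nu+w\bar\kappa'\le\nu+\bar\kappa,$$
which is the first claim.

If $(\Re\lambda,\varpi)\ge(\nu,\varpi)$, these inequalities force $(w\nu,\varpi)=(\nu,\varpi)$ and $(w\bar\kappa',\varpi)=(\bar\kappa,\varpi)$. By the first equality, $\nu-w\nu$ lies in the span of $(\beta_j)_{j\in L}$, so it is orthogonal to $\nu$. As $|w\nu|=|\nu|$, we get $w\nu=\nu$. Thus $w\in W_L$ and $w$ fixes $\varpi$. The second equality now excludes \eqref{strict}, so $\ell$ vanishes on $\cV\cap\ker\ev$.
\end{proof}

\begin{corollary}\label{quot}
If $0\ne\cV'\subset\cV\subset\Ind_L\cY$ are submodules, then every exponent $\lambda$ of $\cV/\cV'$ satisfies $(\Re\lambda,\varpi)<(\nu,\varpi)$.
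\end{corollary}

\begin{proof}
Otherwise the corresponding functional would vanish on $\cV'+(\cV\cap\ker\ev)$, which is all of $\cV$.
\end{proof}

\subsection*{Proof of Theorem B}

\begin{proof}[Proof of (1)]
Let $\lambda$ be an exponent of $\cY$. It is an exponent of every non-zero submodule of $\Ind_L\cY$, and $(\Re\lambda,\varpi)=(\nu,\varpi)$. By Lemma \ref{eigen}, there is an eigenvector $f\in(\Ind_L\cY)[V_\kappa]$ for $\lambda q^{-\kappa}$, with $\kappa$ as far from the walls as we wish.

Let $\cV$ be the submodule generated by the right legs of $f$, and let $\cV'$ be a maximal proper submodule of $\cV$. The image of $f$ in $(\cV/\cV')[V_\kappa]$ is non-zero. By Corollary \ref{kostant}, applied to $D$ and $\mu=\varpi$, the simple module $\cV/\cV'$ has an exponent $\lambda'$ with $(\Re\lambda',\varpi)\ge(\nu,\varpi)$. Corollary \ref{quot} gives $\cV'=0$, so $\cV$ is simple.

Suppose that a non-zero submodule $\cV''$ does not contain $\cV$. Then $(\cV\oplus\cV'')/\cV''\cong\cV$ has the exponent $\lambda$, which contradicts Corollary \ref{quot}.
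\end{proof}

\begin{proof}[Proof of (2)]
\emph{Surjectivity.} Let $\cV$ be a simple $D$-module. By Lemma \ref{finite} and Theorem \ref{growth}, we can choose $\lambda\in\Exp\cV$ such that $\nu=(\Re\lambda)^0$ is maximal for $\le$. Let $L$ be the subset attached to $\Re\lambda$ by \eqref{retract}. The largest quotient of $J_L\cV$ on which each $a_{\varpi_j}$ with $j\notin L$ acts by $a_{\varpi_j}(\lambda)$ is non-zero and finitely generated. Let $\cY$ be a simple quotient of it.

An exponent $\lambda'$ of $\cY$ is an exponent of $\cV$, and $\Re\lambda'=\nu+\sum_{j\in L}c_j\beta_j$ for some real $c_j$. Then $\Re\lambda'\ge\nu+\sum_{c_j<0}c_j\beta_j$, so $(\Re\lambda')^0\ge\nu$ by Langlands' lemma. By maximality $(\Re\lambda')^0=\nu$, so all $c_j\le0$. Thus $(L,\cY)$ is a Langlands datum, and $\cV\cong\mathrm S(L,\cY)$ by \eqref{frob}.

\emph{Injectivity.} Let $\cV$ embed into $\Ind_L\cY$ and $\Ind_{L'}\cY'$ for two Langlands data with parameters $\nu$ and $\nu'$. Let $\ev:\cV\to\cY$ and $\ev':\cV\to\cY'$ be the two surjections, and let $\ell':\cY'\to\C_{\lambda'}$ be non-zero. Proposition \ref{key}, applied to $\ell'\circ\ev'$, gives $\Re\lambda'\le\nu$. Hence $\nu'=(\Re\lambda')^0\le\nu$. By symmetry $\nu=\nu'$, and so $L=L'$.

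Now $(\Re\lambda',\varpi)=(\nu,\varpi)$, so the same proposition shows that $\ell'$ vanishes on $\ev'(\ker\ev)$. This is a submodule of the simple module $\cY'$, so it is zero. Thus $\ev'$ factors through $\cY$, and $\cY\cong\cY'$.
\end{proof}

\begin{remark}
For $\mathrm{SL}(2,\R)$, Theorem B says that the simple modules are the tempered ones and the unique simple submodules of the $\Ind_q(\varepsilon,\lambda)$ with $|\lambda|>1$. By \cite[Theorem A]{GE1}, the tempered ones are the simple constituents of the unitary principal series and the modules $D^\pm_{\sigma,n}$. This agrees with \cite[\S7]{GE1}.
\end{remark}

\begin{remark}
The tempered modules reduce further to analogues of the discrete series. Let $\cV$ be tempered. Choose an exponent $\lambda$ such that the support $L$ of $-\Re\lambda$ in the basis $(\beta_j)$ is minimal, and construct $\cY$ from $\lambda$ and $L$ as in the proof of surjectivity. By minimality, every exponent of $\cY$ has its real part in $-\sum_{j\in L}\R_{>0}\beta_j$, and $\cV$ embeds into $\Ind_L\cY$. An explicit list of the simple modules would require classifying these $\cY$ and decomposing the modules they induce. We leave this open.
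\end{remark}

\end{document}
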